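\documentclass[11pt, twoside, a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\let\s=\sigma
\let\e=\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ch}{\mathfrak{a}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ext}[1]{{\wedge^{#1}}}
\begin{document}

\title{On the optimization of all Lyapunov exponents for typical H\"older cocycles: a proof by orbit surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over an irreducible two-sided subshift of finite type and for any weights $a_1\ge\dots\ge a_d$ with nonzero sum, there is an open and dense set of H\"older $GL(d,\R)$-cocycles for which the combination $a_1\lambda_1+\dots+a_d\lambda_d$ of Lyapunov exponents is maximized by exactly one invariant measure, carried by a periodic orbit. For a generic cocycle the same holds for almost every choice of weights, so the outer envelope of the Lyapunov spectrum has all its curvature at periodic corners. No fiber bunching, irreducibility or domination of the cocycle is assumed.
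\end{abstract}

\section{Introduction}

Given a hyperbolic system and a matrix cocycle over it, one wants to know which invariant measures have extremal Lyapunov exponents. In his ICM address \cite{Bochi}, Bochi asks how complex the measures maximizing the top exponent of a typical cocycle are, and then sets up the optimization of the whole vector of exponents. The model is the rotation set known as the fish \cite{Bousch}, whose curvature is concentrated at corners given by periodic orbits.

We work with an irreducible two-sided subshift of finite type $\s:\Sigma\to\Sigma$ and with the space $\HH$ of $\alpha$-H\"older maps $A:\Sigma\to GL(d,\R)$, in the H\"older topology. Both $d\ge1$ and $\alpha>0$ are arbitrary. Let $\lambda_1(\nu)\ge\dots\ge\lambda_d(\nu)$ be the integrated exponents of an invariant probability $\nu$. For $a$ in the chamber $\ch:=\{a\in\R^d: a_1\ge\dots\ge a_d\}$ we put
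\[
L_a(\nu):=\sum_{i=1}^d a_i\lambda_i(\nu)\,,\qquad \beta_a:=\max_\nu L_a(\nu)\,,\qquad \bar a:=\sum_{i=1}^d a_i\,,
\]
and we call $\nu$ \textit{$a$-maximizing} if $L_a(\nu)=\beta_a$. The choice $a=(1,0,\dots,0)$ gives the top exponent. We say that $A$ is \textit{locked} in the direction $a$ if there is a periodic orbit whose measure is the only $a$-maximizing measure of every cocycle near $A$. Our main result is the following:

\begin{theorem}\label{main}
Let $a\in\ch$ with $\bar a\ne0$. The cocycles locked in the direction $a$ form an open and dense subset of $\HH$. Furthermore, for every $A\in\HH$, the random perturbation $A_\omega$ defined in \eqref{brick} is almost surely locked in the direction $a$.
\end{theorem}

The function $a\mapsto\beta_a$ is the support function, on $\ch$, of the \textit{outer envelope} of \cite{Bochi}: the closed convex hull of the Lyapunov vectors of ergodic measures and of their permutations. The next result says that this convex set typically has its curvature distributed like that of the fish.

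\begin{theorem}\label{shape}
For every cocycle in a residual subset of $\HH$ there is an open subset of $\ch$, of full Lebesgue measure, on which the $a$-maximizing measure is unique, periodic and locally constant in $a$.
\end{theorem}

Both theorems rest on a statement that holds for every cocycle.

\begin{theorem}\label{dom}
Let $A\in\HH$ and $a\in\ch$. There are an ergodic $a$-maximizing measure $\mu$ and $b\in\ch$ such that $L_b\le L_a$, $L_b(\mu)=L_a(\mu)$, and $A$ has a dominated splitting of index $k$ over $\supp\mu$ whenever $b_k>b_{k+1}$. The vector $b$ is obtained by averaging $a$ over each group of equal exponents of $\mu$.
\end{theorem}

For $d=1$ the problem is that of Birkhoff averages. There, periodic maximization is open and dense by \cite{Contreras,HLMXZ}. It is prevalent over one-sided subshifts of finite type by \cite{HKL}, and for smooth functions over analytic expanding circle maps by \cite{GSZ}. For $d\ge2$ there are cocycles without periodic maximizing measures \cite{BM}. For the top exponent, zero entropy is known for some classes of $2\times2$ cocycles \cite{BR,Moh}, and uniqueness for generic continuous cocycles \cite{LT}. Almost additive sequences are studied in \cite{ZCZ}, and existence over countable alphabets in \cite{FG}. Dominated splittings over maximizing sets were obtained by Morris \cite{Morris10} under a boundedness assumption on the products, and by Bochi and Garibaldi \cite{BGa} from extremal norms, which they construct for irreducible, strongly fiber bunched cocycles. We know of no published result giving periodic maximizing measures for a dense set of H\"older cocycles when $d\ge2$, even for the top exponent.

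Our technique comes from Bissacot and Freire \cite{BF}. They study a coercive potential on a countable Markov shift without using a subaction. The pieces of an orbit with large symbols are cut out, the rest is closed up with connecting words from a finite list, and Atkinson's lemma gives the conclusion about supports. Here the large symbols are the long excursions away from the times at which the cocycle expands as it should. Such excursions turn out to be coercive, and the same surgery proves theorem \ref{dom} without any extremal norm.

Domination reduces the problem to a Birkhoff average, but of a potential that may be much rougher than the allowed perturbations, so the method of \cite{Contreras} does not apply. Instead, we show that if the support is infinite then it contains \textit{rectangles}: a long word with two pasts and two futures, in all four combinations. Maximality forces a cross ratio attached to each rectangle to be very close to $1$, and this has probability zero.

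Two limitations should be stated. The hypothesis $\bar a\neq0$ is needed because we use scalar perturbations. Also, our perturbations depend on arbitrarily long words, so the results do not settle Maesumi's conjecture on finite tuples of matrices (see \cite{Bochi}).

Section 2 fixes the notation and section 3 proves theorem \ref{dom}. Sections 4 and 5 show that the maximizing measure of $A_\omega$ is periodic, and section 6 that $A_\omega$ is locked. Section 7 proves theorem \ref{shape}.

\section{Setting and notations}

The subshift $\Sigma$ is given by a $0$--$1$ matrix on a finite alphabet $\mathcal A$, and the distance between $x\ne y$ is $e^{-\min\{|t|\,:\,x_t\ne y_t\}}$. We write $x_{[r,t)}$ for the word $x_r\dots x_{t-1}$, $[U]$ for the cylinder of a word $U$, and $A^n(x)=A(\s^{n-1}x)\cdots A(x)$. The letters $C,c,\theta$ denote positive constants, which may change from line to line and never depend on the lengths of words or orbit segments.

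Let $s_1(M)\ge\dots\ge s_d(M)$ be the singular values of $M$. With $a_{d+1}:=0$, put
\[
\Phi_a(M):=\sum_{i=1}^d a_i\log s_i(M)=\sum_{k=1}^d(a_k-a_{k+1})\log\|\ext kM\|\,.
\]
For $a\in\ch$ this function is subadditive, and $L_a(\nu)=\lim\frac1n\int\Phi_a(A^n)\,d\nu$. Multiplying $A$ by $e^g$ adds $\bar a\int g\,d\nu$ to $L_a(\nu)$.

A \textit{dominated splitting} of index $k$ over a compact invariant set is a continuous invariant splitting $E_k\oplus F_k$, $\dim E_k=k$, with $\|A^n|_{F_k}\|\,\|(A^n|_{E_k})^{-1}\|\le Ce^{-\theta n}$. It is standard that such splittings are unique, H\"older, nested for different $k$, and extend to all nearby invariant sets. We also use the following results.

\begin{fact}[{\cite[Appendix]{Morris13}}]\label{semi}
For a subadditive sequence of continuous functions $f_n$ on a compact invariant set, $\lim\frac1n\max f_n=\max_\nu\lim\frac1n\int f_n\,d\nu$, and an ergodic measure attains the maximum.
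\end{fact}

\begin{fact}[\cite{ATK}]\label{atk}
If $\mu$ is ergodic, $\int\varphi\,d\mu=0$ and $\mu(Q)>0$, then for some $n\ge1$ the set of $x\in Q\cap\s^{-n}Q$ with $|\sum_{t<n}\varphi(\s^tx)|<1$ has positive measure.
\end{fact}

\begin{fact}[\cite{BGo}]\label{bg}
If $s_{k+1}(A^n)/s_k(A^n)\le Ce^{-\theta n}$ on a compact invariant set, then this set has a dominated splitting of index $k$.
\end{fact}

\begin{fact}[\cite{Bousch2}]\label{mane}
If $\psi$ is H\"older on an irreducible subshift of finite type, then $\psi=\max_\nu\int\psi\,d\nu+u\circ\s-u-F$ with $u$ and $F$ H\"older and $F\ge0$.
\end{fact}

\begin{fact}[\cite{BQ}]\label{bq}
A subshift given by a $0$--$1$ matrix on $M$ symbols, with entropy $h$, has a periodic point of period at most $1+Me^{1-h}$.
\end{fact}

Our random perturbation is a Hilbert brick, as in \cite{BZ,HKL}. Fix $A\in\HH$ and a small $\e_0>0$. To each word $U$, of length $m\ge1$, attach a number $g_U$ of modulus at most $\e_0m^{-2}e^{-\alpha m/2}$, and two $d\times d$ matrices $H^\pm_U$ with entries of modulus at most $\e_0m^{-2}e^{-\alpha m}$. All these real coordinates are independent and uniformly distributed, and $\omega$ denotes their collection. Define
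\begin{equation}\label{brick}
\begin{gathered}
A_\omega:=e^{g}(A+H)\,,\qquad g(x):=\sum_{m\ge1}g_{x_{[-\lfloor m/2\rfloor,\,m-\lfloor m/2\rfloor)}}\,,\\
H(x):=\sum_{m\ge1}\big(H^-_{x_{(-m,0]}}+H^+_{x_{[0,m)}}\big)\,.
\end{gathered}
\end{equation}
The H\"older distance from $A_\omega$ to $A$ is at most $C\e_0$, and $\omega\mapsto A_\omega$ is continuous in the uniform norm. Being locked is an open condition by definition, so it is enough to prove the last assertion of theorem \ref{main}.

\section{Proof of the domination result}

We will cut and close orbits twice, here and in section 6, counting time in two different ways. The next definition covers both.

\begin{definition}
Let $V\subset\Sigma$ be nonempty and clopen. A \emph{step} is a segment $x,\dots,\s^nx$ that begins and ends in $V$ and does not visit $V$ in between. Its matrix is $A^n(x)$. We call $V$ a \emph{clock} if $\Phi_a$ is bounded above on the matrices of steps and
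\begin{equation}\label{clock}
\|\ext kA^n(y)-\ext kA^n(x)\|\le Ce^{-\alpha N}\|\ext kA^n(x)\|
\end{equation}
for every step, every $k$, every large $N$ and every $y$ agreeing with $x$ on $[-N,n+N]$.
\end{definition}

The set $V=\Sigma$ is always a clock. Fix a clock, and let $\mathcal K$ be the polytope of those $b\in\ch$ with $\bar b=\bar a$ and $b_1+\dots+b_k\le a_1+\dots+a_k$ for all $k$. Summation by parts gives $\Phi_b\le\Phi_a$ for $b\in\mathcal K$. Let $\Gamma_j(b)$ be the supremum of $\Phi_b$ over the matrices of segments made of $j$ steps, and let
\[
\rho(b):=\lim_j\Gamma_j(b)/j=\inf_j\Gamma_j(b)/j\,.
\]
We assume in this section that $\rho:=\rho(a)$ is finite.

\begin{lemma}\label{choice}
There is $b\in\mathcal K$ with $\rho(b)=\rho$ and the following property. Put $c_k:=b_k-b_{k+1}$ and $J:=\{k<d: c_k>0\}$. For some $\theta_0>0$, the matrix $M$ of any segment of $j$ steps satisfies
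\begin{equation}\label{gap}
\Phi_b(M)+\frac{c_k}{2}\log\frac{s_{k+1}(M)}{s_k(M)}\le(\rho-\theta_0)j+C\qquad\forall k\in J\,.
\end{equation}
\end{lemma}
\proof
Each $\Gamma_j$ is finite and convex on the polytope $\mathcal K$, hence upper semicontinuous \cite[Theorem 10.2]{Roc}. So $\{b\in\mathcal K:\rho(b)\ge\rho\}$ is compact. Take $b$ of least Euclidean norm in it. For $k\in J$, replace both $b_k$ and $b_{k+1}$ by their average. The new vector $b'$ lies in $\mathcal K$ and has smaller norm, so $\rho(b')<\rho$. The left side of \eqref{gap} is $\Phi_{b'}(M)$.
\qed

A \textit{chain} is a segment of $n$ steps together with nonzero vectors $v_k\in\ext k\R^d$, $k\in J\cup\{d\}$, at its first point. Let $v_k(t)$ be the image of $v_k$ after $t$ steps, and $M_{r,t}$ the matrix of the steps between the times $r$ and $t$. The \textit{state} at time $t$ consists of the point reached and the directions of the $v_k(t)$. Put
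\[
S(r,t):=\sum_kc_k\log\frac{|v_k(t)|}{|v_k(r)|}-\rho\,(t-r)\,.
\]
This quantity is additive over adjacent intervals, and for each $\delta>0$
\begin{equation}\label{upper}
S(r,t)\le\Phi_b(M_{r,t})-\rho\,(t-r)\le\delta(t-r)+C_\delta\,.
\end{equation}
Given $\e>0$, take $\delta=\e/16$ and a constant $C_0\ge C_\delta$. An interval $[r,t]$ is \textit{bad} if $S(r,t)<-\e(t-r)-C_0$. A time is \textit{good} if it lies in no bad interval, and a chain is \textit{good} if its first and last times are good. The next lemma plays the role of coercivity.

\begin{lemma}\label{coercive}
If the bad intervals contained in $[r,t]$ cover $j$ integer times, then $S(r,t)\le\e(t-r)/16-\e j/4+C_\delta$.
\end{lemma}
\proof
The union of these intervals has length at least $j/2$. Take a minimal subfamily with the same union and order it from left to right. The intervals in even positions are disjoint, and so are those in odd positions. One of the two families has total length at least $j/4$. Use the definition of bad on its members, and \eqref{upper} on the gaps. The terms $-C_0$ absorb all the terms $C_\delta$ but one.
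\qed

To close good chains we need a linear estimate, similar in purpose to the one in \cite{Kalinin}. We write $\br t:=\min\{t,n-t\}$ and $\angle(u,v):=|u\wedge v|/(|u||v|)$.

\begin{lemma}\label{linear}
Let $0<\theta\le\alpha$, $0<\e'\le\theta/20$ and $C'\ge1$. There are $\eta_0,C>0$ with the following property. Let $B_0,\dots,B_{n-1}$ be invertible matrices, $B_{r,t}=B_{t-1}\cdots B_r$ and $v_t=B_{0,t}v_0\neq0$. Assume that, for all $r\le t$,
\[
\|B_{r,t}\|\le C'e^{\e'(t-r+\br r)}\frac{|v_t|}{|v_r|}\,,\qquad
\frac{s_2(B_{r,t})}{s_1(B_{r,t})}\le C'e^{-\theta(t-r)+\e'\br r}\,.
\]
Let $u_{t+1}=B'_tu_t$, where $\|B'_t-B_t\|\le\eta e^{-\alpha\br t}\|B_t\|$, $|u_0|=|v_0|$, $\angle(u_0,v_0)\le\varrho$ and $\eta,\varrho\le\eta_0$. Then $\frac12\le|u_n|/|v_n|\le2$ and $\angle(u_n,v_n)\le C(\varrho e^{-\theta n/2}+\eta)$.
\end{lemma}
\proof
Rescale $v_0,u_0$ and each pair $B_t,B_t'$ so that $|v_t|=1$ for all $t$. Then $\|B_t\|\le Ce^{\e'\br t}$ and $\|\ext2B_{r,t}\|\le Ce^{-(\theta-2\e')(t-r)+3\e'\br r}$. Suppose that $\frac12\le|u_r|\le2$ for all $r\le t$. From
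\[
u_{r+1}\wedge v_{r+1}=\ext2B_r(u_r\wedge v_r)+(B'_r-B_r)u_r\wedge v_{r+1}
\]
and $\br t\le\br r+t-r$ we get
\begin{align*}
|u_t\wedge v_t|&\le C\varrho e^{-(\theta-2\e')t}+C\eta\sum_{r<t}e^{-(\theta-2\e')(t-r)-(\alpha-4\e')\br r}\\
&\le C\big(\varrho e^{-\theta t/2}+\eta e^{-\theta\br t/2}\big)\,.
\end{align*}
Since $u_t=\pm|u_t|v_t+O(|u_t\wedge v_t|)$, it follows that $\big||u_{t+1}|-|u_t|\big|\le C(\varrho+\eta)e^{-\theta\br t/4}$. The sum of these bounds is less than $1/2$ if $\eta_0$ is small, which closes the induction.
\qed

\begin{lemma}\label{closing}
Let $\e$ be small enough and $C_0\ge C_\delta$. There are $n_0$ and a finite Borel partition of the space of states with the following property. Take a cyclically ordered list of good chains, with $n_i\ge n_0$ steps and total sums $S_i$, each ending in the piece where the next one begins. Concatenating their words gives a periodic point, of (not necessarily least) period $T$, whose measure $\nu$ satisfies
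\[
T\,L_b(\nu)\ge\sum_i(S_i+\rho n_i-C_1)\,,\qquad C_1:=\log 2\sum_k|c_k|\,.
\]
\end{lemma}
\proof
Consider a good chain with $n$ steps. Write $S(r,t)=S(0,t)-S(0,r)$ if $r\le n/2$, and $S(r,t)=S(r,n)-S(t,n)$ otherwise. With \eqref{upper} this gives
\[
S(r,t)\ge-\e(t-r)-2\e\br r-C\,.
\]
Using \eqref{upper} again,
\[
\sum_{k\in J}c_k\log\frac{\|\ext kM_{r,t}\|\,|v_k(r)|}{|v_k(t)|}\le2\e(t-r+\br r)+C\,,
\]
and every term on the left is nonnegative. Also, \eqref{gap} and the first inequality of \eqref{upper} give
\[
\frac{c_k}{2}\log\frac{s_{k+1}(M_{r,t})}{s_k(M_{r,t})}\le-(\theta_0-\e)(t-r)+2\e\br r+C\,.
\]
Since $s_2/s_1$ for $\ext kM$ equals $s_{k+1}/s_k$ for $M$, the matrices $\ext kM_{t,t+1}$, $k\in J$, satisfy the hypotheses of lemma \ref{linear} when $\e$ is small. For $k=d$ the hypotheses are trivial, with $s_2=0$.

Put $\varrho=\eta_0$. As pieces, take products of a cylinder on $[-N,N]$ with sets of directions of diameter at most $\varrho/2$, and take $n_0>N$. The periodic point follows each chain for $N$ extra symbols on both sides. By \eqref{clock}, its matrices are perturbations as in lemma \ref{linear}, with $\eta\le Ce^{-\alpha N}$. Choose $N$, and then $n_0$, so large that $\eta\le\eta_0$ and $C(\varrho e^{-\theta n_0/2}+\eta)\le\varrho/2$.

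A vector that enters a chain within angle $\varrho$ of $v_k(0)$ then enters the next chain in the same way. Along each chain its growth is that of $v_k$, up to a factor $2$. We follow such vectors for many periods and use the first inequality of \eqref{upper}, which holds for any matrix and any vectors.
\qed

\proof[Proof of Theorem \ref{dom}]
Take $V=\Sigma$, so that $\rho=\beta_a=\beta_b$ by fact \ref{semi}, with $b$ as in lemma \ref{choice}. Let $\mu$ be ergodic and $b$-maximizing. Since $L_b\le L_a$, it is $a$-maximizing. By \eqref{gap}, $\lambda_k(\mu)>\lambda_{k+1}(\mu)$ for $k\in J$, so $b$ is constant on each group of equal exponents. Summing $L_a(\mu)-L_b(\mu)=0$ by parts, we see that $a$ and $b$ have the same sum on each group. This proves the last assertion.

For $k\in J\cup\{d\}$, let $v_k(x)$ be a unit vector spanning the $k$-th exterior power of the sum of the $k$ fastest Oseledets directions. Then $S(r,t)$ is a Birkhoff sum of the bounded function
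\[
\varphi(x):=\sum_kc_k\log|\ext kA(x)v_k(x)|-\rho\,,\qquad\int\varphi\,d\mu=0\,.
\]
Fix $\e<\theta_0$ as in lemma \ref{closing}. Let $P$ be the set of points for which the time $0$ is good in the whole two-sided orbit. By Birkhoff's theorem for $\s$ and $\s^{-1}$, we have $\mu(P)>0$ if $C_0$ is large.

Consider the pieces of lemma \ref{closing} that contain the states of a subset of $P$ of positive measure. By ergodicity we can choose, for each ordered pair of them, one \textit{connecting chain} of at least $n_0$ steps that goes from $P$ to $P$ and from the first piece to the second. There are finitely many connecting chains. Almost every chain from $P$ to $P$ with at least $n_0$ steps can be closed with one of them. Since $L_b\le\rho$, lemma \ref{closing} gives $C_2>0$ such that
\begin{equation}\label{bounded}
S(r,t)\le C_2\quad\text{for all good times $r\le t$ of almost every orbit.}
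\end{equation}

Let $n(x)$ be the first return time to $P$, and let $Q$ be the set of $x\in P$ with $S(0,n(x))<-C_2-1$. Suppose that $\mu(Q)>0$. By fact \ref{atk}, there is a typical $x\in Q$ with a good time $n\ge n(x)$ such that $|S(0,n)|<1$. Cutting out the first excursion leaves $S(n(x),n)>C_2$, against \eqref{bounded}. So $\mu(Q)=0$.

The times strictly between $0$ and $n(x)$ are covered by bad intervals inside $[0,n(x)]$. Lemma \ref{coercive} gives $S(0,n(x))\le-3\e\, n(x)/16+C$, so $n(x)$ is essentially bounded. Every time is thus within bounded distance of a good time, and $S(0,n)\ge-\e n-C$ almost everywhere. By \eqref{upper} and continuity, $\Phi_b(A^n)\ge(\rho-\e)n-C$ on $\supp\mu$. Now \eqref{gap} and fact \ref{bg} finish the proof.
\qed

\section{Proof that an infinite support contains rectangles}

From now on $a$ is fixed, $\bar a\ne0$, and all the objects refer to the cocycle $A_\omega$.

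\begin{lemma}\label{quadratic}
For almost every $\omega$ the $a$-maximizing measure $\mu$ is unique. Moreover, there is a constant $C_3$ such that, for all large $m$, all words $U$ of length $m$ and all invariant $\nu$,
\[
|\nu[U]-\mu[U]|^2\le e^{C_3m}\,(\beta_a-L_a(\nu))\,.
\]
\end{lemma}
\proof
Freeze all the coordinates except $s=g_U$, and let $s$ range over $\R$. The function $B(s)=\beta_a$ is convex, and $B'$ has total variation at most $|\bar a|$. Apply the maximal inequality to the measure $B''$. For $M>0$ and all $s$ outside a set of length $C/M$, we get
\[
B(s+t)\le B(s)+tB'(s)+Mt^2/2\qquad\forall t\in\R\,.
\]
Since $L_a(\nu)+t\bar a\,\nu[U]\le B(s+t)$, optimizing in $t$ gives
\[
(\bar a\,\nu[U]-B'(s))^2\le2M(\beta_a-L_a(\nu))\,.
\]
Take $M=e^{Cm}$ with $C>\alpha/2+\log\#\mathcal A$. By the Borel--Cantelli lemma, almost surely this holds for all long words. In particular, every maximizing measure gives $[U]$ the mass $B'(s)/\bar a$.
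\qed

Fix such an $\omega$ and put $X:=\supp\mu$. Let $b$, $c_k$ and $J$ be as in the proof of theorem \ref{dom}. Notice that $b$ takes only finitely many values as $\omega$ varies.

Let $p(m)$ be the number of words of length $m$ in $X$. Let $G_N$ be the graph whose vertices are the words of length $N$ in $X$, and whose edges are those of length $N+1$, going from prefix to suffix. It is strongly connected because $\mu$ is ergodic. Its two-sided paths form an irreducible subshift of finite type $Y_N$, and the $Y_N$ decrease to $X$. For some $N_0$ the dominated splittings extend to $Y_{N_0}$, where we define the H\"older function
\[
\psi:=\sum_{k\in J\cup\{d\}}c_k\log|\det A_\omega|_{E_k}|\,,\qquad E_d:=\R^d\,.
\]
For $\nu$ on $Y_{N_0}$ we have $\int\psi\,d\nu=L_b(\nu)\le L_a(\nu)\le\beta_a$, with equalities for $\mu$. By fact \ref{mane},
\begin{equation}\label{F}
\psi=\beta_a+u\circ\s-u-F\,,\qquad F\ge0\,,\qquad F|_X=0\,.
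\end{equation}
So every invariant measure on $X$ is maximizing, and $X$ is uniquely ergodic.

The use of fact \ref{bq} in the next lemma goes back to \cite{Morris08}. The conclusion is close to the principle, found in \cite{HKL}, that competitive orbits share their word frequencies.

\begin{lemma}\label{balanced}
The subshift $X$ has zero entropy. There is an integer $R\ge2$ such that, for all large $m$, each closed path of length $T$ in $G_{Rm}$ contains each word $U$ of length $m$ exactly $T\mu[U]$ times per period.
\end{lemma}
\proof
Let $\nu$ be the measure of a closed path in $G_N$, with $N\ge N_0$. By \eqref{F}, $\beta_a-L_a(\nu)\le\int F\,d\nu\le Ce^{-\theta N}$. So lemma \ref{quadratic} gives $R$ such that, for $N=Rm$ and $m$ large,
\begin{equation}\label{near}
|\nu[U]-\mu[U]|\le(e\,\#\mathcal A)^{-m}\qquad\text{for all $U$ of length $m$.}
\end{equation}

Apply fact \ref{bq} to the subshift whose symbols are the words of length $N$ in $X$, where two symbols may follow each other if their concatenation occurs in $X$. It has $e^{Nh_{top}(X)+o(N)}$ symbols and entropy at least $Nh_{top}(X)$. So $G_N$ has a closed path of length $e^{o(N)}$. By \eqref{near}, the $e^{o(m)}$ words of length $m$ on this path carry all but $e^{-m}$ of the mass of $\mu$. Hence $\mu$ has zero entropy, and so does $X$, by unique ergodicity.

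Now every simple closed path in $G_{Rm}$ has length at most $p(Rm)=e^{o(m)}$. The frequencies of $U$ on two such paths are rational numbers with denominators $e^{o(m)}$, so \eqref{near} forces them to be equal. Finally, any closed path decomposes into simple ones, and the weights that $\mu$ gives to the edges are a convex combination of those of simple closed paths.
\qed

\begin{lemma}\label{recurrent}
Suppose that $X$ is infinite. For all large $t$ there are an integer $q_t$ with $R^t\le q_t\le CR^t$, and a map $\vartheta_t:X\to\Z/q_t\Z$ that depends only on $x_{[0,R^{t+1})}$ and satisfies $\vartheta_t\circ\s=\vartheta_t+1$. Moreover, for all large $m$ and all words $U$ of length $m$ in $X$:
\begin{enumerate}
\item[i)] $1/(Cm)\le\mu[U]\le C/m$, and so $p(m)\le Cm$;
\item[ii)] two occurrences of $U$ in a point of $X$ start at least $m/C$ apart;
\item[iii)] $U$ occurs in every word of $X$ of length at least $Cm$.
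\end{enumerate}
\end{lemma}
\proof
By lemma \ref{balanced}, the masses of the words of length $R^t$ are rational. Let $q_t$ be their least common denominator. It divides $q_{t+1}$, and it divides the length of every closed path in $G_{R^{t+1}}$. The second property gives the map $\vartheta_t$, which we call the \textit{phase}. Since $X$ is infinite, we also get
\[
R^t\le p(R^t)\le q_t\le p(R^{t+1})\,.
\]
Put $r_t:=q_{t+1}/q_t$. Each phase has mass $1/q_t$, so it contains at most $r_t$ words of length $R^{t+1}$. If $r_t=1$, then $G_{R^{t+1}}$ is a single cycle and $X$ is finite. So $r_t\ge2$.

We claim that
\begin{equation}\label{count}
p(m)\le q_tr_t^2\qquad\text{whenever } R^{t+1}\le m\le q_{t-1}\,.
\end{equation}
For a word of length $m$, there are at most $q_tr_t^2$ choices of its prefix and its suffix of length $R^{t+1}$. Take two words with the same choices, and close their paths in $G_{R^{t+1}}$ with the same return path. By lemma \ref{balanced}, they have the same subwords of length $R^t$, counted with multiplicity. The phase $\vartheta_{t-1}$ of such a subword determines its position, because $m\le q_{t-1}$. So the two words are equal, which proves \eqref{count}.

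Fix $j\ge3$ with $2^{j-1}\ge R$, and call $t$ \textit{high} if $q_{t-1}\ge R^{t+j+1}$. If $t$ is high, then \eqref{count} gives $q_{t+j}\le p(R^{t+j+1})\le q_tr_t^2$, that is,
\[
r_t\ge r_{t+1}\cdots r_{t+j-1}\ge\max\{2r_{t+1},R\}\,.
\]
So if $t$ and $t+1$ are high, then $q_{t+1}=q_tr_t\ge R^{t+j+3}$ and $t+2$ is high. All later times are then high, and $r_t\ge2r_{t+1}$ holds forever, which is absurd. Hence $q_{t-1}<R^{t+j+2}$ for all large $t$.

The lower bound in i) follows from the definition of $q_t$. The upper bound and ii) hold because $U$ determines a phase with $q_t\ge m/C$. For iii), take the least $t$ with $R^t\ge m$. A path in $G_{R^{t+1}}$ longer than $p(R^{t+1})$ contains a closed path, and this closed path contains every word of length $R^t$.
\qed

\begin{definition}
A \emph{rectangle} of size $(n,\ell)$, $\ell\le n$, in a subshift is a list $D=(u_1,u_2,w,v_1,v_2)$ of words such that:
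\begin{enumerate}
\item[i)] $w$ has length $n$ and the other four words have length $\ell$;
\item[ii)] $u_1,u_2$ end with different symbols, and $v_1,v_2$ begin with different symbols;
\item[iii)] the four words $u_iwv_j$ occur in the subshift.
\end{enumerate}
\end{definition}

\begin{lemma}\label{rectangles}
If $X$ is infinite, there is an integer $K$ such that $X$ has rectangles of size $(n,\ell)$ with $\ell\ge n/K$ and $n$ arbitrarily large.
\end{lemma}
\proof
Let $n_t$ be the largest integer for which two points $x^t,y^t\in X$ agree on $[0,n_t)$ and have different phases $\vartheta_t$. Then $n_t<R^{t+1}$ and $p(n_t+1)\ge q_t$, so $n_t$ is comparable to $R^t$. By maximality,
\begin{equation}\label{phase}
\text{points that agree on any $n_t+1$ consecutive places have the same }\vartheta_t\,.
\end{equation}
In particular $x^t_{-1}\ne y^t_{-1}$.

Since $p(m)\le Cm$, there are arbitrarily large $\ell$ with $p(\ell+1)-p(\ell)\le C$. For such $\ell$, at most $C$ words of length $\ell$ have two different left extensions by one symbol. By i) of lemma \ref{recurrent}, each of them has a bounded number of left extensions by $\ell$ symbols. So, among the $t$ with $n_t\ge\ell$, the pair $(x^t_{[-\ell,\ell)},y^t_{[-\ell,\ell)})$ takes a number of values that is bounded independently of $\ell$. Hence there are $t,t'$ with the same pair and $\ell\le n_t<n_{t'}\le K\ell$, where $K$ does not depend on $\ell$.

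Let $n\ge\ell$ be the length of the longest common prefix of $x^t_{[0,n_t)}$ and $x^{t'}_{[0,n_{t'})}$. If $n>n_t-\ell$, then \eqref{phase} gives
\[
\vartheta_t(x^t)=\vartheta_t(x^{t'})=\vartheta_t(y^{t'})=\vartheta_t(y^t)\,,
\]
a contradiction. So $n+\ell\le n_t$, and the words read by $x^t,y^t,x^{t'},y^{t'}$ on $[-\ell,n+\ell)$ form a rectangle.
\qed

\section{Proof that $\supp\mu$ is finite}

We first attach a cross ratio to four sequences of matrices. Write complex matrices in blocks, as $G=\left(\begin{smallmatrix}\mathsf p&\mathsf q\\ \mathsf r&\mathsf D\end{smallmatrix}\right)$ with $\mathsf p$ a scalar. A compact set $\mathcal G$ of such matrices is \textit{$\kappa$-contracting} if, for each $G\in\mathcal G$, the maps
\[
\xi\mapsto\frac{\mathsf r+\mathsf D\xi}{\mathsf p+\mathsf q\xi}\quad\text{on columns,}\qquad
\zeta\mapsto\frac{\mathsf q+\zeta\mathsf D}{\mathsf p+\zeta\mathsf r}\quad\text{on rows}
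\]
have nonvanishing denominators on the closed ball of radius $1/2$, and send it into itself with Lipschitz constant at most $e^{-\kappa}$. A compact set of block diagonal matrices with $\|\mathsf D\|<e^{-\kappa}|\mathsf p|$ has a $\kappa$-contracting neighborhood.

For a sequence $(G_t)_{t\in\Z}$ in $\mathcal G$, there is a unique sequence $\xi_t$ in the ball such that $G_t(1,\xi_t)=\mathsf m_t\,(1,\xi_{t+1})$ for some scalars $\mathsf m_t$. For four sequences $G^{ij}$, $i,j\in\{1,2\}$, we put
\[
\mathcal R:=\prod_{t\in\Z}\frac{\mathsf m^{11}_t\,\mathsf m^{22}_t}{\mathsf m^{12}_t\,\mathsf m^{21}_t}\,.
\]

\begin{lemma}\label{four}
Let $\kappa\le\alpha/2$. Suppose that $t_+-t_-$ is large and that, for all $i,j,t$,
\[
\|G^{1j}_t-G^{2j}_t\|\le Ce^{-\alpha(t-t_-)}\,,\qquad\|G^{i1}_t-G^{i2}_t\|\le Ce^{-\alpha(t_+-t)}\,.
\]
Then the product converges and $|\mathcal R-1|\le Ce^{-\kappa(t_+-t_-)}$. If the matrices depend holomorphically on parameters, with these bounds uniform, then $\mathcal R$ is holomorphic.
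\end{lemma}
\proof
By contraction, the factors tend to $1$ exponentially and uniformly as $t\to\pm\infty$, and each $\xi_t$ is a uniform limit of holomorphic functions. This gives convergence and holomorphy.

Let $t_0$ be the integer part of $(t_-+t_+)/2$. Replace $G^{ij}_t$ by $G_t^{i1}$ for $t<t_0$ and by $G^{1j}_t$ for $t\ge t_0$. The changes in the matrices add up to at most $Ce^{-\alpha(t_+-t_-)/2}$. By contraction, so do the changes in the $\xi_t$ and the relative changes in the $\mathsf m_t$. So it is enough to treat the new sequences.

For these, the factors with $t<t_0$ equal $1$, and $\xi^i:=\xi_{t_0}^{ij}$ depends only on $i$. The product of the $\mathsf m_t^{ij}$ over $t_0\le t<T$ is the first coordinate of $G^{1j}_{T-1}\cdots G^{1j}_{t_0}(1,\xi^i)$. Up to a factor independent of $i$, this is $1+\zeta^j_T\xi^i$, where $\zeta^j_T$ is obtained by iterating the row maps backwards from $0$. As $T\to\infty$, $\zeta^j_T$ tends to a limit $\zeta^j$. Hence
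\[
\mathcal R=\frac{(1+\zeta^1\xi^1)(1+\zeta^2\xi^2)}{(1+\zeta^2\xi^1)(1+\zeta^1\xi^2)}=1+O\big(|\xi^1-\xi^2|\,|\zeta^1-\zeta^2|\big)\,.
\]
Finally, since $\kappa<\alpha$, contraction gives $|\xi^1-\xi^2|\le Ce^{-\kappa(t_0-t_-)}$ and $|\zeta^1-\zeta^2|\le Ce^{-\kappa(t_+-t_0)}$.
\qed

Let $Y\subset\Sigma$ be a subshift of finite type. We say that $A_\omega$ is \textit{$\kappa$-dominated} on $Y$ if, for each $k\in J\cup\{d\}$, there is a locally constant field $Q_k$ of real bases of $\ext k\R^d$ such that all the matrices
\begin{equation}\label{frames}
Q_k(\s x)^{-1}\,\ext kA_\omega(x)\,Q_k(x)\,,\qquad x\in Y\,,
\end{equation}
lie in the interior of one $\kappa$-contracting set. Put
\[
\gamma:=\min_{k\in J}\,(\lambda_k(\mu)-\lambda_{k+1}(\mu))\,,
\]
with $\gamma=\infty$ if $J$ is empty.

For each $\kappa<\gamma$, the cocycle $A_\omega$ is $\kappa$-dominated on $Y_N$ when $N$ is large. Indeed, over $X$ the line $\ext kE_k$ dominates an invariant hyperplane. By unique ergodicity and fact \ref{semi}, it does so at a uniform rate larger than $\kappa$. Averaging along orbits gives a continuous inner product in which this is seen in one iterate. As $X$ is totally disconnected, there is a continuous orthonormal basis adapted to the splitting, and we approximate it by a locally constant one.

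Assume that $A_\omega$ is $\kappa$-dominated on $Y$, with $\kappa\le\alpha/2$. If $x,y\in Y$ agree on $[0,n)$ and $n$ is large, let $x*y\in Y$ be the point equal to $x$ on $(-\infty,n)$ and to $y$ on $[0,\infty)$. Take $x^1,x^2,y^1,y^2\in Y$ agreeing on $[0,n)$. Let $\mathcal R_k$ be the cross ratio of the matrices \eqref{frames} along the four orbits of $x^i*y^j$, and define the \textit{twist}
\[
\tau(x^1,x^2;y^1,y^2):=\sum_{k\in J\cup\{d\}}c_k\log\mathcal R_k\,.
\]
It is additive in each pair: $\tau(x^1,x^2;\cdot)+\tau(x^2,x^3;\cdot)=\tau(x^1,x^3;\cdot)$, and likewise for the $y^j$. By lemma \ref{four},
\begin{equation}\label{deep}
|\tau|\le Ce^{-\kappa(n+\ell)}\quad\text{if } x^1_{[-\ell,n)}=x^2_{[-\ell,n)}\ \text{ or }\ y^1_{[0,n+\ell)}=y^2_{[0,n+\ell)}\,.
\end{equation}
For each rectangle $D$ of $Y$ we fix once and for all points $x^i,y^j\in Y$ with $x^i_{[-\ell,n)}=u_iw$ and $y^j_{[0,n+\ell)}=wv_j$. We write $\tau_D(\omega)$ for their twist. By additivity and \eqref{deep}, another choice of points changes the twist by at most $Ce^{-\kappa(n+\ell)}$.

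\begin{lemma}\label{small}
If $Y=Y_N$, $N\ge N_0$, and $D$ is a rectangle of $X$ with $n$ large, then $|\tau_D|\le Ce^{-\kappa(n+\ell)}$.
\end{lemma}
\proof
For $x,y\in X$ agreeing on $[0,n)$, let $\mathcal C(x,y):=\sum_{t\in\Z}F(\s^t(x*y))$. This is finite and nonnegative, and $\mathcal C(x,x)=0$. The function $\log|\mathsf m_0|$ associated with $\ext kA_\omega$ differs from $\log|\det A_\omega|_{E_k}|$ by a H\"older coboundary, and coboundaries telescope. So \eqref{F} gives, for points of $X$,
\[
\tau(x^1,x^2;y^1,y^2)=-\sum_{i,j}(-1)^{i+j}\,\mathcal C(x^i,y^j)\,.
\]
Let $x,y,z\in X$ read the words $u_iw$, $wv_j$ and $u_iwv_j$, with $w$ on $[0,n)$. By \eqref{deep}, the three numbers
\begin{gather*}
\tau(x,z;x,z)=\mathcal C(x,z)+\mathcal C(z,x)\,,\qquad \tau(z,y;z,y)=\mathcal C(z,y)+\mathcal C(y,z)\,,\\
\tau(x,z;y,z)=\mathcal C(x,z)+\mathcal C(z,y)-\mathcal C(x,y)
\end{gather*}
are $O(e^{-\kappa(n+\ell)})$. As $\mathcal C\ge0$, so is $\mathcal C(x,y)$. This holds for all $i,j$, and the lemma follows by computing the twist with points of $X$.
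\qed

When $\gamma\ge\alpha/2$, a scalar perturbation will contradict lemma \ref{small}. When $\gamma<\alpha/2$ we need to perturb the matrices, and for this we use a H\"older version of Lenz's uniformity theorem \cite{Lenz}.

\begin{lemma}\label{uniform}
Let $X$ be infinite and let $B$ be a H\"older matrix cocycle over $(X,\s)$ or $(X,\s^{-1})$, with nonzero products and finite top exponent $\lambda$. Then $\frac1n\log\|B^n\|\to\lambda$ uniformly.
\end{lemma}
\proof
We treat $\s$ and assume $\lambda=0$. By fact \ref{semi}, $\|B^n\|\le C_\delta e^{\delta n}$ for each $\delta>0$. Suppose that $\|B^n(x)\|\le e^{-\e n}$ for arbitrarily large $n$ and some $x=x(n)$. If $y$ agrees with $x$ on $[-n,2n)$, telescoping gives $\|B^n(y)-B^n(x)\|\le Cn\,C_\delta^2e^{\delta n-\theta n}$. So $\|B^n(y)\|\le e^{-cn}$ for large $n$, with $c=c(\e)$. By iii) of lemma \ref{recurrent}, there is an integer $C$ such that every orbit segment of length $Cn$ contains such a piece. Then $\|B^{Cn}\|\le C_\delta^2e^{\delta Cn-cn}<1$ everywhere, if $\delta$ is small and $n$ is large. This contradicts $\lambda=0$.
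\qed

Given $0<\e<1/4$ and a rectangle $D$ of $Y$, put
\[
h:=\lfloor\e n\rfloor\,,\qquad t_1:=h-1\,,\qquad t_2:=n-h\,,\qquad m:=t_2-t_1\,,\qquad f_D:=e^{\kappa m}\tau_D\,.
\]
Place $u_1wv_1$ on $[-\ell,n+\ell)$, and let $U$ and $U'$ be its subwords on $[-1,t_1]$ and $[t_2,n]$. Let $s$ be an entry of $H^-_U$ and $s'$ an entry of $H^+_{U'}$. Moving these two coordinates by $s$ and $s'$ turns $A_\omega$ into
\begin{equation}\label{perturb}
A_\omega+e^g\,(s\chi Z+s'\chi'Z')\,,
\end{equation}
where $Z,Z'$ are matrix units, and $\chi,\chi'$ are the indicator functions of $\{x_{[-h,0]}=U\}$ and $\{x_{[0,h]}=U'\}$.

Along the orbits of $x^i*y^j$, the function $\chi$ does not depend on $i$ for $t>t_1$, nor on $j$ for $t<n$. The function $\chi'$ does not depend on $i$ for $t\ge0$, nor on $j$ for $t<t_2$. So lemma \ref{four} applies with $t_-=t_1$ and $t_+=t_2$. It shows that $f_D$ is holomorphic and bounded by a constant on a complex bidisc in $(s,s')$ whose radius does not depend on $D$. By Cauchy's estimates, its derivatives of order at most $3$ are bounded on half that bidisc.

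\begin{lemma}\label{large}
Suppose that $X$ is infinite and $\gamma<\alpha/2$. There is $c_0>0$ with the following property. Let $\gamma-\delta<\kappa<\gamma$ and $2\delta<\kappa\min\{c_0\e,1/K\}$, and let $A_\omega$ be $\kappa$-dominated on $Y=Y_N$, $N\ge N_0$. Then each rectangle $D$ of $X$ with $\ell\ge n/K$ and $n$ large has entries $s,s'$ such that $|\partial_s\partial_{s'}f_D|\ge e^{-3\delta n}$.
\end{lemma}
\proof
Changing the points that define $\tau_D$ changes $f_D$ by at most $Ce^{-\kappa\ell}$ on the bidisc. This follows from additivity and lemma \ref{four}, with $t_-=t_1-\ell$ or with $t_+=t_2+\ell$. The same bound then holds for the mixed derivative. So we may assume that $x^1=y^1=z$, where $z\in X$ reads $u_1wv_1$.

In the four sequences of matrices, we give the terms of \eqref{perturb} separate variables. We use $s_1$ for the term with $\chi$ at time $t_1$, which is present only for $i=1$, and $s_2$ for all the other terms with $\chi$. Likewise, we use $s'_1$ for the term with $\chi'$ at time $t_2$, present only for $j=1$, and $s_2'$ for the others. Then
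\[
\partial_s\partial_{s'}=(\partial_{s_1}+\partial_{s_2})(\partial_{s'_1}+\partial_{s'_2})\,.
\]
If $\chi=1$ at a time $t$ with $h/2\le t<t_1$, then $w_{[0,t]}$ occurs twice in $w$, at distance $t_1-t$. By ii) of lemma \ref{recurrent}, there is $c_0\in(0,1/4)$ such that this never happens for $t>t_1-c_0h$. So, when $s_1=0$, lemma \ref{four} applies with $t_-=t_1-\lfloor c_0h\rfloor$. In the same way, when $s'_1=0$, it applies with $t_+=t_2+\lfloor c_0h\rfloor$. By Cauchy's estimates,
\begin{equation}\label{split}
\partial_s\partial_{s'}f_D=e^{\kappa m}\,\partial_{s_1}\partial_{s'_1}\tau+O(e^{-\kappa c_0h}+e^{-\kappa\ell})\,,
\end{equation}
and the error is $o(e^{-2\delta n})$.

Only the sequence along $z$ involves both $s_1$ and $s_1'$. Let $M(s_1,s_1')$ be the product of its matrices at the times $t_1,\dots,t_2$, with $s_2=s_2'=0$. Let $\Pi_k$ be the projection onto $E_k$ along $F_k$ at $\s^{t_2+1}z$, with $\Pi_d$ the identity. The perturbation multiplies the product of the $\mathsf m_t$ along $z$ by the same factor as the component, along the dominating line, of the image of $\ext kE_k$. Therefore
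\begin{equation}\label{direct}
\partial_{s_1}\partial_{s'_1}\tau=\sum_kc_k\,\partial_{s_1}\partial_{s_1'}\log\big|\det\big(\Pi_kM(s_1,s'_1)|_{E_k(\s^{t_1}z)}\big)\big|\,.
\end{equation}
The right side makes sense for arbitrary real matrices $Z,Z'$ and is bilinear in them. So it is enough to make it large for some $Z,Z'$ of bounded norm: it is then comparably large for some pair of matrix units.

The splittings of indices in $J$ decompose $\R^d$ into invariant H\"older bundles. Choose $k\in J$ with $\lambda_k-\lambda_{k+1}=\gamma$. Let $\mathcal E^+$ be the last bundle in $E_k$ and $\mathcal E^-$ the first one in $F_k$. Let $Z$ map $\mathcal E^+(\s^{t_1}z)$ into $\mathcal E^-(\s^{t_1+1}z)$, let $Z'$ map $\mathcal E^-(\s^{t_2}z)$ into $\mathcal E^+(\s^{t_2+1}z)$, and let both vanish on the other bundles.

For $k'<k$ the perturbation vanishes on $E_{k'}$. For $k'>k$ it preserves $E_{k'}$, where each of the two perturbed matrices is block triangular with unchanged diagonal blocks. So only the term of index $k$ survives in \eqref{direct}. Up to the values of $e^g$, it equals
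\[
c_k\operatorname{tr}(T_1Z'T_2Z)\,,\qquad T_1:=\big(A_\omega^{m+1}(\s^{t_1}z)|_{\mathcal E^+}\big)^{-1}\,,\quad T_2:=A_\omega^{m-1}(\s^{t_1+1}z)|_{\mathcal E^-}\,.
\]
Taking $Z,Z'$ of rank one, built from the top singular vectors of $T_1$ and $T_2$, makes the trace equal to $\|T_1\|\,\|T_2\|$.

Apply lemma \ref{uniform} to the inverse cocycle composed with the projection onto $\mathcal E^+$, and to $A_\omega$ composed with the projection onto $\mathcal E^-$. Their top exponents are $-\lambda_k$ and $\lambda_{k+1}$, so $\|T_1\|\,\|T_2\|\ge e^{-(\gamma+\delta)m}$ for large $n$. Hence the main term in \eqref{split} is at least $ce^{-2\delta n}$ in modulus, for some pair of matrix units.
\qed

Now we let $\omega$ vary. Fix a subshift of finite type $Y$, one of the possible vectors $b$, an integer $K$, and positive rationals $\kappa\le\alpha/2$, $\e<1/4$ and $\delta>h_{top}(Y)$. The set of $\omega$ for which $A_\omega$ is $\kappa$-dominated on $Y$ is open. It is a countable union of open sets $W$ on which the bases, the contracting sets and the radius of the bidisc can be taken independent of $\omega$. There are countably many choices of all these data, $W$ included.

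\begin{lemma}\label{rare}
For almost every $\omega\in W$, the following statements hold for all but finitely many rectangles $D$ of $Y$.
\begin{enumerate}
\item[i)] If $\kappa(1+1/K)>\alpha/2+6\delta$, then $|\tau_D|>e^{-\kappa(1+1/K)n+\delta n}$.
\item[ii)] If $\kappa/(6K)>\alpha\e+11\delta$, then there are no entries $s,s'$ for which both $|f_D|\le e^{-\kappa n/(2K)}$ and $|\partial_s\partial_{s'}f_D|\ge e^{-3\delta n}$.
\end{enumerate}
\end{lemma}
\proof
There are at most $Cne^{5\delta n}$ rectangles with $|w|=n$. We bound the probability of failure for each one and use the Borel--Cantelli lemma.

For i), let $\hat U$ be the subword of $u_1wv_1$ on $[-1,n]$. Every other window of length $n+2$ misses either the negative places or the places from $n$ on. So in the four points $x^i*y^j$, the occurrences of $\hat U$ cancel in the alternating sum, except for the one on $[-1,n]$ with $i=j=1$. Hence $\tau_D$ is an affine function of $g_{\hat U}$ with slope $\sum_k kc_k=\bar a\ne0$. The probability of failure is at most $Cn^2e^{\alpha n/2-\kappa(1+1/K)n+\delta n}$, which is enough.

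For ii) we use an elementary estimate. If $|\phi''|\le C$ on an interval of length at most $1$, and $\eta'\le1$, then the set $\{|\phi|\le\eta,\ |\phi'|\ge\eta'\}$ has length at most $C\eta/\eta'^2$. Indeed, cut the interval into $O(1/\eta')$ pieces on which $\phi'$ varies by at most $\eta'/2$. Each piece contributes at most $4\eta/\eta'$.

Put $\eta=e^{-\kappa n/(2K)}$. In case of failure, either $|f_D|\le\eta$ and $|\partial_sf_D|\ge\eta^{1/3}$, or $|\partial_sf_D|\le\eta^{1/3}$ and $|\partial_{s'}\partial_sf_D|\ge e^{-3\delta n}$. For large $n$, the whole range of $s$ or $s'$ lies in half the bidisc around any point of $W$. We apply the estimate on each coordinate line that meets $W$, and divide by the length of that range. The probability of failure is at most $Cn^2e^{\alpha\e n-\kappa n/(6K)+6\delta n}$, which is again enough.
\qed

\proof[Proof of the periodicity in Theorem \ref{main}]
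Take $\omega$ that satisfies lemma \ref{quadratic}, and lemma \ref{rare} for every choice of data with $\omega\in W$. Suppose that $X$ is infinite, and let $K$ be given by lemma \ref{rectangles}. In both cases below we take $Y=Y_N$ with $N$ so large that $A_\omega$ is $\kappa$-dominated on $Y$ and $h_{top}(Y)<\delta$. This is possible because $h_{top}(Y_N)\to h_{top}(X)=0$.

If $\gamma\ge\alpha/2$, choose $\kappa<\alpha/2$ and $\delta$ with $\kappa(1+1/K)>\alpha/2+6\delta$. The rectangles of lemma \ref{rectangles} satisfy $|\tau_D|\le Ce^{-\kappa(1+1/K)n}$ by lemma \ref{small}. This contradicts i) of lemma \ref{rare}.

If $\gamma<\alpha/2$, choose $\e<1/4$ with $\alpha\e<\gamma/(12K)$. Then choose $\delta$ small and $\kappa\in(\gamma-\delta,\gamma)$, so that the inequalities in lemma \ref{large} and in ii) of lemma \ref{rare} hold. The same rectangles satisfy $|f_D|\le Ce^{-\kappa n/K}$ by lemma \ref{small}, and they have a large mixed derivative by lemma \ref{large}. This contradicts ii).

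So $X$ is finite, and $\mu$ is carried by a periodic orbit.
\qed

\section{Proof that the periodic orbit is locked}

Call a matrix \textit{nonresonant} if its eigenvalues are simple, only complex conjugate eigenvalues have equal moduli, and the arguments in $(0,\pi)$ of its eigenvalues are, together with $\pi$, rationally independent. The other matrices form a Lebesgue null set. Let $O$ be a periodic orbit, of period $|O|$. A long word of $O$ occurs once per period, so the return matrix of $A_\omega$ on $O$ is an invertible affine function of the corresponding $H^+_U$. Hence, almost surely, all the return matrices are nonresonant.

In the next two lemmas, $A$ is a cocycle with an $a$-maximizing periodic orbit $O\ne\Sigma$ whose return matrix is nonresonant. We multiply $A$ and each nearby cocycle by a constant, so that $L_a$ vanishes on $O$. For any of these cocycles we put
\[
B_k:=e^{-(\lambda_1+\dots+\lambda_k)}\ext kA\,,
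\]
with its own exponents on $O$. Then $\Phi_a(A^n)=\sum_k(a_k-a_{k+1})\log\|B_k^n\|$. Along $O$, the norms $\|B_k^n\|$ are bounded away from $0$ and $\infty$, uniformly near $A$.

Let $V$ be the set of points $x$ such that $x_{[-N_1,N_1]}$ does not occur in $O$, where $N_1$ is large. A \textit{stay} is a run of consecutive points outside $V$. A stay follows $O$, at a distance that decays exponentially from both ends, starting from $e^{-N_1}$. Recall that if all the partial products of a sequence of matrices are bounded by $C$, then changes of total norm $\eta\le1$ alter these products by at most $C^2e^C\eta$. So the norms $\|B_k^n\|$ are bounded away from $0$ and $\infty$ along stays and along steps, and \eqref{clock} holds. Thus $V$ is a clock. We write $\Gamma_j(A)$ and $\rho(A)$ for the quantities $\Gamma_j(a)$ and $\rho(a)$ of section 3.

\begin{lemma}\label{nonpos}
We have $\rho(A)\le0$.
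\end{lemma}
\proof
Suppose that $\rho=\rho(A)>0$. Take $b$ from lemma \ref{choice} and $\e<\rho$ as in lemma \ref{closing}. Since $\Gamma_j(b)\ge j\rho$, for each $j$ there is a chain of $j$ steps with $S(0,j)\ge-1$: take an almost optimal segment and the most expanded vectors. By lemma \ref{coercive}, at most $j/4+C$ of its times are not good.

For large $j$ we therefore find two good times, with states in the same piece, that are $n$ steps apart, with $n$ as large as we wish. By lemma \ref{closing}, the chain between them closes up to a periodic orbit with $T\,L_b(\nu)\ge(\rho-\e)n-C_0-C_1>0$. This contradicts $L_b\le L_a\le0$.
\qed

\begin{lemma}\label{robust}
If $\rho(A)<0$, then $A$ is locked in the direction $a$.
\end{lemma}
\proof
Fix $j$ with $\Gamma_j(A)<0$. It is enough to show that $\Gamma_j(A')<0$ for all $A'$ near $A$. Indeed, an ergodic measure $\nu$ not carried by $O$ has $\nu(V)>0$, and then its value of $L_a$ for $A'$ is at most $\nu(V)\Gamma_j(A')/j<0$.

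Suppose that $A_i\to A$, and that each $A_i$ has a segment of $j$ steps with $\Phi_a\ge-1/i$. Let $B_{i,k}$ be the normalized exterior powers of $A_i$. Fix a large $N$. In each maximal stay longer than $3N$, call \textit{core} what is left after removing $N$ points at each end. Along a core of length $T\ge N$, the product of the $B_{i,k}$ differs by $O(e^{-\alpha N})$ from $B_{i,k}^T(o)$, for some $o\in O$.

Write the return matrix of $A_i$ at $o$ as $P_iK_i\Delta_iP_i^{-1}$. Here $\Delta_i$ is positive diagonal, $K_i$ is block diagonal with blocks $\pm1$ or rotations and commutes with $\Delta_i$, and all the factors converge to the corresponding factors $P,K_\infty,\Delta$ for $A$. The normalized powers of $\ext k\Delta_i$ and of $\ext k\Delta$ converge, at a uniform exponential rate, to the same coordinate projection. By Kronecker's theorem and nonresonance, each power $K_i^q$ is a limit of powers $K_\infty^{q'}$ with $q'\equiv q\pmod 2$ and $q'\to\infty$. So there is $T'\ge N$, congruent to $T$ modulo $|O|$, such that for all $k$
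\[
\|B_{i,k}^T(o)-B_k^{T'}(o)\|\le Ce^{-\theta N}+o(1)\qquad\text{as } i\to\infty\,.
\]

Replace the word of each core by the word of length $T'$ read from $o$. The result is again a segment of $j$ steps. Outside the cores there are at most $(3N+1)j$ matrices. Each one changes by $O(e^{-\alpha N})+o(1)$ when we pass to the new segment and from $A_i$ to $A$. All the partial products are bounded in terms of $j$. So the products of the $B_k$ along the new segment differ from those of the $B_{i,k}$ along the old one by at most $C(j)Ne^{-\theta N}+o(1)$.

The old products have norms bounded above, and the one with $k=d$ is also bounded below. Since $\Phi_a\ge-1/i$, the norms with $a_k>a_{k+1}$ are bounded below too. Letting $i\to\infty$ and then $N\to\infty$, we get $\Gamma_j(A)\ge0$, a contradiction.
\qed

\proof[End of the proof of Theorem \ref{main}]
If $\Sigma$ is a single periodic orbit, there is nothing to prove. Otherwise, by section 5 and lemma \ref{nonpos}, for almost every $\omega$ there are $O$ and $N_1$ as above with $\rho(A_\omega)\le0$.

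Fix $O$ and $N_1$, among countably many choices. Multiplying the cocycle by $\exp(-t\,\mathbf 1_V/\bar a)$ does not change it on $O$, and lowers $\rho$ by exactly $t$. This operation moves $\omega$ along a line in the finitely many coordinates $g_U$ with $U$ of length $2N_1+1$. So each such line contains at most one point with $\rho=0$. By Fubini's theorem, the event $\rho(A_\omega)=0$ has probability zero, and lemma \ref{robust} completes the proof.
\qed

\section{The case of almost every direction}

The law of $A_\omega$ does not depend on $a$, and this allows us to treat all directions at once.

\proof[Proof of Theorem \ref{shape}]
For a periodic orbit $O$, let $\mathcal N_O(\omega)$ be the set of $a\in\ch$ for which $O$ is $a$-maximizing for $A_\omega$. It is a closed convex cone, and the condition $a\in\mathcal N_O(\omega)$ is Borel in $(\omega,a)$. By theorem \ref{main} and Fubini's theorem, almost every $\omega$ has two properties. First, the countably many cones $\mathcal N_O(\omega)$ cover almost all of $\ch$. Second, $A_\omega$ is locked in every rational direction with $\bar a\ne0$.

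Fix such an $\omega$ and an integer $i\geq1$. Boundaries of convex sets are null. So there are finitely many polytopes, each inside some cone $\mathcal N_O(\omega)$ and with rational vertices off the hyperplane $\bar a=0$, whose interiors cover the intersection of $\ch$ with the unit ball up to measure $1/i$. At each vertex, the orbit $O$ of its cone is the only maximizing measure for all the cocycles near $A_\omega$. Since $L_a$ is linear in $a$, the same is then true on the whole polytope.

Hence, for each $i$, there is an open and dense set of cocycles that admit such a family of polytopes. The intersection of these sets is residual. For a cocycle in it, we take the union of the interiors of all its polytopes and of their positive multiples.
\qed

\end{document}
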